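\documentclass[12pt]{article}

\usepackage{amssymb,amsmath}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent {\bf #1:}}{\hfill$\Box$ \vspace{2 ex}}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\rad}{rad}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\eps{\varepsilon}

\title{Rational points on almost all curves in a family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

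\tableofcontents

\section{Introduction}

When a variety over $\Q$ moves in a family $\pi:X\to\A^N$, each rational section of $\pi$ supplies a rational point on almost every fiber. If the fibers are finite, Hilbert's irreducibility theorem says that $100\%$ of them have no further rational points. The same has long been expected when the fibers are curves of genus at least two. The basic case is the family of hyperelliptic curves
$$C_f:\ z^2=f(x,y)=f_0x^n+f_1x^{n-1}y+\cdots+f_ny^n,\qquad n=2g+2\geq 6,$$
where $f$ runs over integral binary forms of nonzero discriminant, ordered by the height $\max|f_i|$. This family has no rational section, so for each $g$ the curves with a rational point should have density zero.

In \cite{AIT2}, Bhargava, Gross, and Wang classified the rational orbits of $\SL_n$ on pairs of symmetric bilinear forms with invariant form $f$, and explained how a rational point of $C_f$ produces such an orbit. By counting integral orbits, Bhargava \cite{Bh} showed that the upper density of the curves with a rational point is $o(2^{-g})$ as $g\to\infty$. The same representation shows that a positive proportion of the locally soluble curves have no point of odd degree \cite{BGW}; both results have now been extended to global fields \cite{BSW}. For curves with a marked point, orbit counting \cite{BG} and Chabauty's method show that the proportion with only the obvious points tends to $1$ with the genus \cite{PS,SW}. In any fixed genus, these theorems leave a positive proportion of the curves undecided. Stoll \cite[Conjecture 1]{St} conjectured, for $g=2$, that the average number of rational points on the curves of height at most $B$ is asymptotic to a constant times $B^{-1/2}$. Poonen and Voloch \cite[Conjecture 2.2]{PV} conjectured that $100\%$ of the hypersurfaces of degree $d>r+1$ in $\P^r$ have no rational point.

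In this paper we establish the expected behavior for {\it every} family of curves of genus at least two over affine space. More generally, suppose that all subvarieties of positive dimension in the geometric generic fiber of $\pi$ are of general type. We show that there is a $\delta>0$ such that, for all but $O(B^{N-\delta})$ of the integer points $b\in[-B,B]^N$, every rational point of $X_b$ lies on a rational section (Theorem \ref{thm:main}).

For hyperelliptic curves we obtain an asymptotic formula. For every $g\geq2$ there is an explicit constant $c_n>0$ with
$$\#\{f:\ \max|f_i|\leq B,\ C_f(\Q)\neq\emptyset\}\ \sim\ c_nB^{n+1/2}$$
(Theorem \ref{thm:count}). Thus $100\%$ of the hyperelliptic curves of each genus $g\geq2$ have no rational point, and $100\%$ of the locally soluble ones violate the Hasse principle. The same theorem gives Stoll's conjecture and its analogue in every genus.

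The Diophantine input is Vojta's height inequality, stated below as Theorem \ref{thm:vojta}. It was conjectured in \cite{Vo87,Vo98}, and a proof with a Lean formalization has recently been released by OpenAI \cite{OAI}. That work is a preprint. We rely on the accounts of it in \cite[Appendix A]{Manin} and \cite[\S2]{Cond}, and have not checked its proof. All of our main results depend on it. A reader who prefers to treat the inequality as a conjecture should read them as consequences of Vojta's conjecture for rational points over $\Q$.

Applied to the total space $X$, the inequality bounds the height of a point by a power of the height of its fiber, as in the work of Ih \cite{Ih}. This does not say how many fibers have a point. We apply it instead to tuples of points lying in $k$ fibers that are {\it close to one another}. Each new point adds a definite amount to the height attached to the canonical class, while the displacement to its fiber subtracts very little. For large $k$ the tuples must satisfy an algebraic relation. So the points above a small cube lie on a subvariety of smaller dimension, and we can repeat the argument on still smaller cubes.

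Fibered powers were introduced into this subject by Caporaso, Harris, and Mazur \cite{CHM}. We borrow from them, and from \cite{Ab,AV}, the passage from a relation among $k$ points to a condition on one point. The use of short intervals is in the spirit of Bombieri, Granville, and Pintz \cite{BGP} and of Vojta's work on B\"uchi's problem \cite{Vo00}. Vojta's inequality is applied to other counting problems in \cite{McK,Manin,Cond}, and Granville \cite{Gr} used the $abc$ conjecture to count points on quadratic twists of a fixed curve.

The plan of the paper is as follows. In Section \ref{sec:forms} we construct pluricanonical forms that remain regular on all fiber products, and in Section \ref{sec:spec} we use them to prove the general theorem. Section \ref{sec:hyp} treats three examples, and shows that:
\begin{enumerate}
\item $100\%$ of the curves $C_f$ of genus $g\geq2$ have no points of degree less than $g$, apart from those pulled back from $\P^1$;
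\item $100\%$ of the hyperelliptic curves of genus $g\geq2$ with a marked rational Weierstrass point have no other rational point;
\item $100\%$ of the plane curves of degree $d\geq4$, and of the hypersurfaces of degree $d\geq 2r-1$ in $\P^r$ for $r\geq3$, have no rational point.
\end{enumerate}
The last statement settles the conjecture of Poonen and Voloch for curves and surfaces. We do not treat the range $r+2\leq d\leq 2r-2$, and none of our exponents $\delta$ is explicit. In Section \ref{sec:ab} we turn to families of abelian varieties, where additional points are expected to be common, and show that they are almost never of polynomial height. Section \ref{sec:count} contains the proof of the asymptotic formula.

\section{Heights and logarithmic forms}\label{sec:forms}

In this section we recall Vojta's inequality and construct the differential forms to which we will apply it. A {\it variety} is an integral quasi-projective scheme over a field, which is $\Q$ unless another is named. Subvarieties are locally closed. A variety is of general type if a smooth projective model is.

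\subsection{Vojta's inequality}

We fix a projective embedding of each quasi-projective $\Q$-scheme, and write $H$ for the absolute height and $h=\log H$. For any morphism $\psi$ we have
\begin{equation}\label{eq:funct}
h(\psi(P))\ll h(P)+1.
\end{equation}
If a line bundle $L$ on a projective variety has a nonzero section, then $h_L$ is bounded below away from the zeros of that section.

Given a variety $Y$ and a model $\mathcal Y$ of finite type over $\Z$, let $N_Y(P)$ be the sum of $\log p$ over the primes $p$ at which $P\in Y(\Q)$ does not extend to a $\Z_{(p)}$-point of $\mathcal Y$. Up to $O(1)$ this is independent of the model. When $Y=W\smallsetminus D$ with $W$ projective, it is the truncated counting function of $D$.

\begin{theorem}[{\cite[Theorem A]{OAI}}; conjectured in {\cite[Conjecture 2.3]{Vo98}}]\label{thm:vojta}
Let $W$ be a smooth projective variety over $\Q$, let $D$ be a simple normal crossings divisor on $W$, possibly empty, and let $\eps>0$. Then for all $P\in W(\Q)$ outside a proper closed subset,
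$$h_{\omega_W(D)}(P)\leq N_{W\smallsetminus D}(P)+\eps h(P)+O(1).$$
\end{theorem}

The case $D=0$ suffices for everything in Sections \ref{sec:spec}--\ref{sec:ab}.

\subsection{Logarithmic forms}

Let $F/E$ be a finitely generated extension of fields of characteristic zero, of transcendence degree $r$. An {\it $m$-form} on $F/E$ is an element of the one-dimensional space $(\wedge^r\Omega_{F/E})^{\otimes m}$. We call an $m$-form $s$ {\it logarithmic} if, for every valuation ring $\cO\supset\Q$ of the algebraic closure $\overline F$, we can write
\begin{equation}\label{eq:log}
s=a\,(\dlog u_1\wedge\cdots\wedge\dlog u_r)^{\otimes m},\qquad a\in\cO,\quad u_i\in\overline F^\times.
\end{equation}
This is a version of boundedness for the K\"ahler seminorms of Temkin \cite{Te}.

Of any two vectors in a one-dimensional $\overline F$-space, one is an $\cO$-multiple of the other. Hence products and $\overline\Q$-linear combinations of logarithmic forms are logarithmic. The notion is preserved by automorphisms of $F$ that preserve $E$. By restricting valuation rings, we see that it is also preserved by extension of the base field $E$, and that the exterior product of logarithmic $m$-forms on several $E$-varieties is logarithmic on their product.

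\begin{lemma}\label{lem:poles}
Let $W\to S$ be a dominant morphism of smooth varieties, and let $s$ be a logarithmic $m$-form on $\Q(W)/\Q(S)$, viewed as a rational section of $\omega_{W/S}^m$. Along a prime divisor $\Gamma\subset W$, the section $s$ has a pole of order at most $m$. It has no pole if $\Gamma$ does not dominate $S$.
\end{lemma}

\begin{proof}
Let $c\in S$ be the image of the generic point of $\Gamma$. Choose $y_1,\ldots,y_d\in\cO_{S,c}$ such that $dy=dy_1\wedge\cdots\wedge dy_d$ generates $\omega_S$ at $c$. If $c$ is not the generic point, we can take $y_1$ to vanish at $c$. The order of $s$ along $\Gamma$ is that of the rational section $s\cdot(dy)^m$ of $\omega_W^m$.

Write $s$ in the form \eqref{eq:log} for a valuation ring extending $\cO_{W,\Gamma}$. The elements $a$ and $u_i$ lie in a finite extension of $\Q(W)$, in which this valuation has a discrete valuation ring $\cO'$ with uniformizer $\varpi$. The $\cO'$-module spanned by $\Omega_{\cO'/\Q}$ and $\dlog\varpi$ is free of rank $\dim W$, and contains $\dlog u$ for every $u\neq0$. Since the ramification is tame, its top exterior power is spanned by a local generator of $\omega_W(\Gamma)$. Hence $s\cdot(dy)^m$ is a local section of $\omega_W(\Gamma)^m$. If $y_1$ vanishes at $c$, then writing $dy_1=y_1\dlog y_1$ shows that it is $y_1^m$ times such a section, and so is regular.
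\end{proof}

\begin{corollary}\label{cor:gauss}
Let $Y$ be a smooth variety, and let $\alpha_0,\ldots,\alpha_l$ be nonzero regular differential forms of top degree on $Y$ that are logarithmic on $\Q(Y)/\Q$. Let $\eps>0$. Then for all $P\in Y(\Q)$ outside a proper closed subset,
$$h\big((\alpha_0:\cdots:\alpha_l)(P)\big)\leq N_Y(P)+\eps h(P)+O(1).$$
\end{corollary}

\begin{proof}
Write $Y=W\smallsetminus D$ with $(W,D)$ as in Theorem \ref{thm:vojta}. By Lemma \ref{lem:poles}, the $\alpha_i$ are global sections of $\omega_W(D)$. Away from their common zeros, the left side is therefore at most $h_{\omega_W(D)}(P)+O(1)$.
\end{proof}

\subsection{Forms on fiber products}

Let $Z\to S$ be a dominant morphism of varieties with geometrically integral generic fiber. Suppose that $s_0\neq0$ and $s_1$ are logarithmic $m$-forms on $\Q(Z)/\Q(S)$, with $m\geq1$, that are regular on a smooth projective model of the generic fiber. We then call $\varphi=s_1/s_0\in\Q(Z)$ a {\it logarithmic ratio} of weight $m$. Logarithmic ratios pull back under any dominant base change.

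\begin{proposition}\label{prop:product}
Let $S'$ be a smooth projective variety, and for $1\leq j\leq k$ let $\varphi_j$ be a logarithmic ratio of weight $m$ for $Z_j\to S'$. Let $W$ be a smooth projective variety with a morphism to $S'$, whose generic fiber is birational to the product of the generic fibers of the $Z_j$. Assume that each $\varphi_j$ defines a morphism $W\to\P^1$. Then
$\omega_{W/S'}^m\otimes\bigotimes_j\varphi_j^*\cO(-1)$
has a nonzero section.
\end{proposition}

\begin{proof}
Let $s$ be the exterior product of the denominators of the $\varphi_j$. For each subset $J$ of $\{1,\ldots,k\}$, the form $s\prod_{j\in J}\varphi_j$ is an exterior product of numerators and denominators. It is thus logarithmic, and regular on the generic fiber. By Lemma \ref{lem:poles}, it is a global section of $\omega_{W/S'}^m$. Given a prime divisor, take $J$ to be the set of $j$ for which $\varphi_j$ has a pole along it. We find that the divisor of $s$ is at least the sum of the polar divisors of the $\varphi_j$.
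\end{proof}

\begin{proposition}\label{prop:exist}
Let $Z\to S$ be a dominant morphism of varieties, whose geometric generic fiber $F$ is integral of positive dimension.
\begin{enumerate}
\item[{\rm(a)}] If $F$ is of general type, there is a logarithmic ratio transcendental over $\Q(S)$.
\item[{\rm(b)}] If $F$ is an abelian variety that is not defined over $\overline\Q$, there is a logarithmic ratio transcendental over $\Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $E=\Q(S)$. Choose an algebraically closed subfield $L\subset\overline E$ of least transcendence degree such that $F$ is birational to a variety defined over $L$. Spread that variety out to a family $p:Y\to S_1$ of projective varieties over $\overline\Q$, where $L$ is the algebraic closure of $\overline\Q(S_1)$. By the choice of $L$, this family has maximal variation. In case (b) we have $\dim S_1>0$.

By \cite[Theorem 0.3]{AK}, after altering $S_1$ and modifying $Y$ we may assume that $p$ is weakly semistable. This means that $S_1$ is smooth, that $p$ is toroidal and equidimensional with reduced fibers, and that the boundary of $Y$ is the preimage of the boundary of $S_1$. The sheaf of relative logarithmic differentials is then locally free, and is generated \'etale locally by elements $\dlog u$. As the fibers are reduced, its determinant is $\omega=\omega_{Y/S_1}$. A valuation ring $\cO\supset\Q$ of the algebraic closure of $\overline\Q(Y)$ has a center on $Y$, and is strictly henselian, so maps to any \'etale neighborhood of that center. It follows that every global section of $\omega^m$ is logarithmic. Such a section is also regular on the generic fiber, which is smooth and projective.

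We now use the following positivity theorem. For a fiber space $q:\widetilde Y\to S_1$ of smooth projective varieties with maximal variation, the sheaf $q_*\omega_{\widetilde Y/S_1}^m$ is big for some $m>0$, provided that the geometric generic fiber is of general type (Koll\'ar \cite{Ko}) or is birational to an abelian variety (Kawamata \cite[Theorem 1.1]{Ka}). Here bigness implies that, for a very ample $M$, some reflexive symmetric power tensored with $M^{-1}$ is generically generated by global sections. Apply this to a resolution of $Y$ and multiply forms. We get a nonzero section $\sigma$ of some $\omega^{m_0}\otimes p^*M^{-1}$, defined over the complement of a subset of codimension two in $S_1$. It extends to $Y$, because $p$ is equidimensional and $Y$ is normal.

In case (a), choose $m_1$ such that $p_*\omega^{m_1}$ has rank at least two. For large $a$, the bundle $\omega^{m_1}\otimes p^*M^a$ has two sections whose ratio is nonconstant on the generic fiber, and we multiply them by $\sigma^a$. In case (b), we multiply two independent sections of $M$ by $\sigma$. After base change to $\overline E$, we obtain regular logarithmic forms $s_0,s_1$ on a smooth projective model of $F$. Their ratio is transcendental over $E$ in case (a), and over $\Q$ in case (b).

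These forms are defined over a finite Galois extension $E'/E$. The coefficients of the polynomial
$$\prod_{\tau\in\Gal(E'/E)}\big(\tau(s_0)\,w-\tau(s_1)\big)$$
in $w$ are regular logarithmic forms of a common weight, defined over $E$. Dividing by the leading coefficient, we see that $s_1/s_0$ is a root of a monic polynomial whose coefficients are logarithmic ratios. One of these coefficients must have the required transcendence.
\end{proof}

\section{Specialization results}\label{sec:spec}

\subsection{Sporadic points}

Let $X$ be a quasi-projective $\Q$-scheme with a morphism $\pi:X\to\A^N$. A point $P\in X(\Q)$ is {\it expected} if $P=s(\pi(P))$ for a section $s$ of $\pi$, defined over $\Q$ on some open neighborhood of $\pi(P)$. Otherwise $P$ is {\it sporadic}. Thus the expected points are the specializations of the $K$-points of the generic fiber $X_K$, where $K=\Q(\A^N)$.

Fix an embedding $K\subset\CC$, and put $X_\CC=X_K\otimes_K\CC$. We consider two conditions, neither of which depends on the embedding:
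\begin{enumerate}
\item[(H)] every subvariety of $X_\CC$ of positive dimension is of general type;
\item[(A)] $X_\CC$ is a simple abelian variety that is not defined over $\overline\Q$.
\end{enumerate}
A family satisfying (H) will be called {\it hyperbolic}. By a {\it cube} we mean a cube in $\R^N$ with sides parallel to the axes.

\begin{theorem}\label{thm:main}
Suppose that $\pi$ is hyperbolic, and let $\kappa\geq1$. There is a $\delta>0$ such that, for every $T\geq2$ and every cube $\Omega\subset[-T^\kappa,T^\kappa]^N$ of side $T$, the number of $b\in\Omega\cap\Z^N$ for which $X_b$ has a sporadic point is $O(T^{N-\delta})$.
\end{theorem}

\begin{theorem}\label{thm:poly}
Suppose that $\pi$ satisfies {\rm(H)} or {\rm(A)}, and let $\kappa\geq1$. There is a $\delta>0$ such that, for every cube $\Omega$ of side $T\geq2$, the number of $b\in\Omega\cap\Z^N$ for which $X_b$ has a sporadic point of height $H\leq T^\kappa$ is $O(T^{N-\delta})$.
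\end{theorem}

For example, let $X_K$ be a smooth projective geometrically integral curve of genus at least two, which may be isotrivial. Then $\pi$ is hyperbolic, and $X_K(K)$ is finite by the Mordell conjecture over finitely generated fields. Theorem \ref{thm:main} says that specialization $X_K(K)\to X_b(\Q)$ is a bijection for all but $O(B^{N-\delta})$ of the integer points $b\in[-B,B]^N$.

\subsection{Preliminary bounds}

We will often use two elementary facts about a cube of side $T\geq2$. A nonzero polynomial of bounded degree has $O(T^{N-1})$ integer zeros in it. For a fixed nonzero $v\in\Z^N$, its integer points lie on $O(T^{N-1})$ lines of direction $v$.

The first lemma (compare \cite{Ih}) shows that Theorem \ref{thm:poly} implies Theorem \ref{thm:main}.

\begin{lemma}\label{lem:height}
If $\pi$ is hyperbolic, then $h(P)\ll h(\pi(P))+1$ for all $P\in X(\Q)$ with $\pi(P)$ outside a fixed hypersurface.
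\end{lemma}

\begin{proof}
By Noetherian induction, it suffices to prove the bound on a dense open subset of each closed subvariety $Y\subset X$ that dominates $\A^N$. Let $W$ be a smooth projective model of $Y$ on which $\pi$ is a morphism to $\P^N$, and let $A$ be ample on $W$. By (H), some $\omega_W^m\otimes A^{-1}$ has a nonzero section on the generic fiber. Hence $\omega_W^m\otimes A^{-1}\otimes\pi^*\cO(a)$ has a nonzero section for large $a$. Outside a proper closed subset, Theorem \ref{thm:vojta} now gives
$$h_A(P)\leq m\,h_{\omega_W}(P)+a\,h(\pi(P))+O(1)\leq\tfrac12h_A(P)+a\,h(\pi(P))+O(1),$$
as required.
\end{proof}

Next we need a uniform version of Hilbert's theorem. Call a polynomial over $\Q$ {\it controlled} if its degree is $O(1)$ and its coefficients have height $T^{O(1)}$. Resultants of controlled polynomials are controlled. So are their irreducible factors, suitably scaled, by Gelfond's inequality. The following bound is known; see Walkowiak \cite{Wa}.

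\begin{lemma}\label{lem:hb}
Let $G\in\Q[s,w]$ be controlled and irreducible, of degree $e\geq1$ in $w$. The number of integers $s=O(T)$ for which $G(s,w)$ has a rational root is $O(T^{1/e+\eps})$.
\end{lemma}

\begin{proof}
Clear denominators and multiply $w$ by the leading coefficient, so that $G$ becomes integral and monic in $w$. The roots in question are then integers bounded by some $T_1=T^{O(1)}$, with $T_1\geq T$. If $G$ is not absolutely irreducible, it has $O(1)$ rational zeros by B\'ezout's theorem. Otherwise, Heath-Brown's theorem (\cite[Theorem 15]{HB}, \cite[Theorem 1]{BHB}) bounds the number of integer zeros in the box by
$$O\big(M^\eps\exp(\log T\log T_1/\log M)\big),$$
where $M$ is the largest value of $T^iT_1^j$ over the monomials $s^iw^j$ of $G$. Since $T_1^e\leq M\leq T^{O(1)}$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $\Xi$ be an affine variety, and let $G\in\Q[\Xi\times\A^N][w]$ be monic of degree $e\geq2$ and irreducible over $\overline{\Q(\Xi)}$. There is a dense open set $U\subset\Xi\times\A^N$ with the following property. For $\xi\in\Xi(\Q)$ with $H(\xi)\leq T^\kappa$, a cube of side $T\geq2$ contains $O(T^{N-1+1/e+\eps})$ integer points $b$ such that $H(b)\leq T^\kappa$, $(\xi,b)\in U$, and $G(\xi,b,w)$ has a rational root.
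\end{lemma}

\begin{proof}
By Bertini's theorem \cite[\S6]{Jo}, the polynomial $G(\xi,b+sv,w)$ in $s$ and $w$ is absolutely irreducible for general $(\xi,b,v)$. Fix a nonzero $v\in\Z^N$ for which this holds on a dense open set $U$ of pairs $(\xi,b)$. The points to be counted lie on $O(T^{N-1})$ lines of direction $v$. On each line, take one of them as origin and apply Lemma \ref{lem:hb}.
\end{proof}

\subsection{Points in nearby fibers}

We prove Theorem \ref{thm:poly} in a form that allows parameters. A {\it system} is a quasi-projective $\Q$-scheme $\Xi$ together with a reduced locally closed subscheme $Z\subset\Xi\times X$. Its fibers $Z_\xi$ are subschemes of $X$. Theorem \ref{thm:poly} is the case of the next proposition in which $\Xi$ is a point and $Z=X_{\rm red}$.

\begin{proposition}\label{prop:induct}
Suppose that $\pi$ satisfies {\rm(H)} or {\rm(A)}. For every system $(\Xi,Z)$ and every $\kappa\geq1$, there is a $\delta>0$ with the following property. If $\Omega$ is a cube of side $T\geq2$ and $\xi\in\Xi(\Q)$ has $H(\xi)\leq T^\kappa$, then the sporadic points $P\in Z_\xi(\Q)$ with $H(P)\leq T^\kappa$ lie above $O(T^{N-\delta})$ points of $\Omega\cap\Z^N$. The implied constant is independent of $\xi$, $\Omega$, and $T$.
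\end{proposition}

\begin{proof}
We use induction on the largest dimension of a fiber of $Z\to\Xi$, and then on $\dim Z$, proving the statement for all $\kappa$ at once. The empty system is trivial. We may assume that $T$ is large, that $Z$ and $\Xi$ are varieties, and that $Z$ dominates $\Xi$. By induction we may discard any proper closed subset of $Z$, and so we may shrink $Z$ and $\Xi$ freely. By \eqref{eq:funct}, the image of one of our points $(\xi,P)$ under any fixed morphism has height $T^{O(1)}$.

After shrinking, $Z\to\Xi$ factors through a finite cover $\Xi_1\to\Xi$ whose function field is the algebraic closure of $\Q(\Xi)$ in $\Q(Z)$. Each $\xi$ has boundedly many preimages in $\Xi_1$, and those lying below one of our points have height $T^{O(1)}$. So we may replace $\Xi$ by $\Xi_1$. Shrinking again, we may assume that $\Xi$ is smooth and affine, and that $Z\to\Xi$ is smooth with geometrically integral fibers, of dimension $e$ say.

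Put $S=\Xi\times\A^N$, and let $\rho:Z\to S$ be the map $(\xi,P)\mapsto(\xi,\pi(P))$. We first dispose of three cases.

If $\rho$ is not dominant, a nonzero element of $\Q[\Xi][t_1,\ldots,t_N]$ vanishes on its image. Shrink $\Xi$ so that one of its coefficients is a unit. The count is then $O(T^{N-1})$.

If $\rho$ is dominant and $\Q(S)$ is not algebraically closed in $\Q(Z)$, choose $w\in\Q(Z)$ with a monic minimal polynomial $G\in\Q[S][w]$ of degree at least two. Since $\Q(\Xi)$ is algebraically closed in $\Q(Z)$, the polynomial $G$ is irreducible over $\overline{\Q(\Xi)}$. Shrink $Z$ so that $w$ is regular and $\rho(Z)$ lies in the open set of Lemma \ref{lem:cover}. The count is then $O(T^{N-1/2+\eps})$.

If $\rho$ is birational, shrink $Z$ so that $\rho$ is an open immersion. Then each $Z_\xi$ is a section over an open subset of $\A^N$, and has no sporadic points.

In the remaining case, the generic fiber of $\rho$ is geometrically integral of positive dimension. We treat it in three steps.

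\medskip\noindent{\it Step 1: a function that is usually large.}
Extend the embedding $K\subset\CC$ to $\Q(S)$. The geometric generic fiber of $\rho$ becomes a subvariety of $X_\CC$. Under (H), it is of general type. Under (A), it is either of general type or dense, by Ueno's theorem that a subvariety of an abelian variety with finite stabilizer is of general type \cite[Theorem 10.9]{Ue}. If it is of general type, apply Proposition \ref{prop:exist}(a) to $\rho$. If it is dense, apply Proposition \ref{prop:exist}(b) to the dominant component of $X\to\A^N$, and pull back to $S$. In both cases we get a logarithmic ratio $\varphi$ for $\rho$, of some weight $m$, that is transcendental over $\Q(\Xi)$.

Shrink $Z$ so that $\varphi$ is regular and all fibers of the map $Z\to\Xi\times\A^1$ given by $(\xi,\varphi)$ have dimension less than $e$. This map makes $Z$ a system over $\Xi\times\A^1$, for which the proposition holds with some exponent $\delta_1\leq1$. Put $\gamma=\delta_1/4$. There are $O(T^{2\gamma})$ rational numbers of height at most $T^\gamma$, so the points with $H(\varphi(\xi,P))\leq T^\gamma$ contribute $O(T^{N-\delta_1/2})$. From now on we consider only points with
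\begin{equation}\label{eq:large}
h(\varphi(\xi,P))>\gamma\log T.
\end{equation}

\medskip\noindent{\it Step 2: a relation among points in nearby fibers.}
For $j\geq0$, let
$$W_j=\{(\xi,a,P_1,\ldots,P_j):\ (\xi,a)\in S,\ P_i\in Z_\xi\}.$$
This is a smooth variety, and the projections $W_{j+1}\to W_j$ are smooth with fibers $Z_\xi$. Fix a smooth projective compactification $\overline\Xi$ of $\Xi$. For an integer $k$ to be chosen, put $S'=\overline\Xi\times\P^N\times(\P^N)^k$, and map $W_k$ to $S'$ by
$$(\xi,a,P_1,\ldots,P_k)\mapsto(\xi,a,u_1,\ldots,u_k),\qquad u_i=\pi(P_i)-a.$$
Then $W_k$ is the fiber product of the pullbacks of $Z\to S$ along the $k$ dominant maps $(\xi,a,u)\mapsto(\xi,a+u_i)$. Choose a smooth projective compactification $W$ of $W_k$ on which the map to $S'$ and the functions $\varphi(\xi,P_i)$ extend to morphisms. By Proposition \ref{prop:product}, outside a proper closed subset of $W$ we have
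\begin{equation}\label{eq:lower}
h_{\omega_W}\geq\sum_{i=1}^k\Big(\frac1m h(\varphi(\xi,P_i))-(N+1)h(u_i)\Big)+h_{\omega_{\overline\Xi}}(\xi)-(N+1)h(a)-O(1).
\end{equation}

Put $\theta=\gamma/(2m(N+1))$, and cover $\Omega$ by $O(T^{(1-\theta)N})$ cubes of side $T^\theta$. For one such cube $\Omega'$, let $\Sigma$ be the set of sporadic points $P\in Z_\xi(\Q)$ that satisfy $H(P)\leq T^\kappa$, $\pi(P)\in\Omega'\cap\Z^N$, and \eqref{eq:large}. Suppose that $a\in\pi(\Sigma)$ and $P_1,\ldots,P_k\in\Sigma$. Then $h(u_i)\leq\theta\log T$, so the right side of \eqref{eq:lower} is at least
$$\Big(\frac{k\gamma}{2m}-c_1\Big)\log T-O(1).$$
Here $c_1$ accounts for $\xi$ and $a$, and is {\it independent of $k$}. Fix $k$ with $k\gamma/(2m)\geq c_1+1$. The logarithmic height of our tuple on $W$ is at most $c_2\log T$, for some constant $c_2$. Theorem \ref{thm:vojta}, with $D=0$ and $\eps=1/(2c_2)$, gives $h_{\omega_W}\leq\frac12\log T+O(1)$ outside a proper closed subset. For large $T$ the two bounds are incompatible. So there is a dense open set $U_k\subset W_k$, independent of $T$, $\xi$, and $\Omega'$, that contains none of these tuples once $T$ is large.

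\medskip\noindent{\it Step 3: lowering the dimension.}
For $0\leq j<k$, let $U_j\subset W_j$ be the image of $U_k$. It is a dense open set. Let
$$Z^{(j)}=\{(w,P)\in W_{j+1}:\ w\in U_j,\ (w,P)\notin U_{j+1}\}\subset U_j\times X.$$
This is a system over $U_j$. Each of its fibers is a proper closed subset of some $Z_\xi$, and so has dimension less than $e$.

The points with $\rho(\xi,P)\notin U_0$ lie in a proper closed subset of $Z$, and are accounted for by induction. We may therefore restrict to cubes $\Omega'$ for which some $a\in\pi(\Sigma)$ has $(\xi,a)\in U_0$. Take $j$ maximal such that $w=(\xi,a,P_1,\ldots,P_j)$ lies in $U_j$ for some $P_1,\ldots,P_j\in\Sigma$. By Step 2 we have $j<k$, and by maximality $\Sigma$ is contained in the fiber of $Z^{(j)}$ above $w$.

The heights of $w$ and of the points of $\Sigma$ are bounded by a fixed power of $T^\theta$. So the induction hypothesis applies to $Z^{(j)}$ and $\Omega'$, and gives $\#\pi(\Sigma)\ll T^{\theta(N-\delta_2)}$, with one $\delta_2>0$ for all $j<k$. Summing over the cubes $\Omega'$ gives $O(T^{N-\theta\delta_2})$. This completes the induction, and with it the proofs of Theorems \ref{thm:main} and \ref{thm:poly}.
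\end{proof}

\section{Examples of hyperbolic families}\label{sec:hyp}

To apply Theorem \ref{thm:main} we must verify (H) and find the $K$-points of the generic fiber. We do this for three families. We say that an algebraic point $P$ of a hyperelliptic curve is {\it pulled back from $\P^1$} if $\Q(P)$ has degree two over the field of definition of the image of $P$ in $\P^1$. Such points have even degree.

\subsection{Hyperelliptic curves and their points of low degree}

Let $V=\A^{n+1}$ be the space of binary forms of degree $n=2g+2\geq6$, and let $C$ be the generic curve $z^2=f(x,y)$ over $K=\Q(V)$. Let $J$ be its Jacobian, and $\mathfrak d$ the class of a fiber of $C\to\P^1$. The Galois group of $f$ over $K$ is $S_n$, so $J$ is geometrically simple by Zarhin's theorem \cite{Za}. The following fact is well known.

\begin{lemma}\label{lem:pic}
The $K$-points of the Picard scheme of $C$ are the multiples of $\mathfrak d$. In particular, $C(K)$ is empty.
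\end{lemma}

\begin{proof}
The hypersurface $z^2=f(x,1)$ in $V\times\A^2$ is an affine space, as we can solve for $f_n$. So the affine part of $C$ has trivial Picard group. Its complement is a single closed point of class $\mathfrak d$, whence $\Pic(C)=\Z\mathfrak d$. A $K$-point $c$ of the Picard scheme is represented by a line bundle over $K(\sqrt{f_0})$, where $C$ has a point. Taking the norm gives $2c\in\Z\mathfrak d$. After subtracting a multiple of $\mathfrak d$, we have $2c=0$ or $2c=\mathfrak d$. The solutions of these equations correspond to the unordered factorizations of $f$ into two forms of even, respectively odd, degree (see \cite[\S\S4.3--4.4]{AIT2} and \cite{BGW}). Only the trivial factorization is fixed by $S_n$, so $c=0$.
\end{proof}

\begin{corollary}\label{cor:low}
Let $g\geq2$. There is a $\delta>0$ such that, for all but $O(B^{n+1-\delta})$ of the integral forms $f$ of height at most $B$, every point of $C_f$ of degree less than $g$ is pulled back from $\P^1$. In particular, $100\%$ of the curves $C_f$ have no point of odd degree less than $g$.
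\end{corollary}

\begin{proof}
Let $1\leq e<g$. Over the open set of separable forms, let $X$ be the locus of effective classes in the relative Picard scheme $\Pic^e$. Then $X_\CC$ is a proper closed subvariety of a simple abelian variety, so (H) holds by Ueno's theorem. By Theorem \ref{thm:main} and Lemma \ref{lem:pic}, for all but $O(B^{n+1-\delta})$ forms $f$, every effective rational divisor of degree $e$ on $C_f$ has class in $\Z\mathfrak d$. Since $e<g$, the effective divisors in such a class are pullbacks of divisors on $\P^1$.
\end{proof}

\subsection{Hyperelliptic curves with a marked Weierstrass point}\label{sec:odd}

Consider next the curves
\begin{equation}\label{eq:odd}
z^2=x^{2g+1}+a_2x^{2g-1}+\cdots+a_{2g+1},\qquad a_i\in\Z,
\end{equation}
ordered by the height $\max|a_i|^{1/i}$. The first assertion below was predicted in \cite{BG}. It was proved for a positive proportion of curves when $g\geq3$ in \cite{PS}. The assertion on quadratic points was proved for a positive proportion when $g\geq4$ in \cite{LS}.

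\begin{corollary}\label{cor:odd}
For every $g\geq2$, the point $\infty$ is the only rational point on $100\%$ of the curves \eqref{eq:odd}. Moreover, on $100\%$ of them, every other point of degree less than $g$ is pulled back from $\P^1$.
\end{corollary}

\begin{proof}
The hypersurface \eqref{eq:odd} is again an affine space. Since the generic curve has the rational point $\infty$, the $K$-points of its Picard scheme are the multiples of $\infty$. Its Jacobian is geometrically simple by \cite{Za}. Cover the box $|a_i|\leq B^i$ by cubes of side $T=B^2$, and apply Theorem \ref{thm:main} to each, as in the previous proof. For all but a proportion $O(B^{-2\delta})$ of the curves, every effective rational divisor of degree $e<g$ is linearly equivalent to $e\infty$. The functions with poles bounded by $e\infty$ are polynomials in $x$, and the corollary follows.
\end{proof}

\subsection{Plane curves and hypersurfaces}

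\begin{corollary}\label{cor:pv}
Suppose that $r=2$ and $d\geq4$, or that $r\geq3$ and $d\geq2r-1$. Put $N=\binom{r+d}{d}$. There is a $\delta>0$ such that only $O(B^{N-\delta})$ of the integral forms of degree $d$ in $r+1$ variables, with coefficients at most $B$ in absolute value, have a zero in $\P^r(\Q)$. In particular, $100\%$ of the locally soluble hypersurfaces of degree $d$ in $\P^r$ violate the Hasse principle.
\end{corollary}

\begin{proof}
Let $X\subset\A^N\times\P^r$ be the universal hypersurface. We may choose the embedding $K\subset\CC$ so that $X_\CC$ is very general. It is of general type, since $d\geq r+2$. Its proper subvarieties of positive dimension are of general type by Xu \cite{Xu} when $r=3$. When $r\geq4$, this is due to Ein \cite{Ein} for divisors and to Voisin \cite{Voi} in higher codimension. Thus (H) holds.

As $d>r$, the form $\sum_{i=0}^r2^ix_i^d$ has no zero in $\P^r(\Q_2)$. Neither does any form $2$-adically close to it. The rational forms with this property are Zariski dense, so $X_K(K)$ is empty and every rational point of $X$ is sporadic. Theorem \ref{thm:main} gives the bound. The locally soluble forms have positive density by \cite[Theorem 3.6]{PV}.
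\end{proof}

\section{Examples with abelian generic fiber}\label{sec:ab}

Under (A) one does not expect the conclusion of Theorem \ref{thm:main}, since half of all elliptic curves should have positive rank. Theorem \ref{thm:poly} shows that the additional points must be very large. Laga and Thorne \cite{LT1,LT2} used the reduction theory of orbits to prove lower bounds of this kind with specific exponents. Here the exponent is arbitrary.

\begin{corollary}\label{cor:ab}
Let $\kappa\geq1$.
\begin{enumerate}
\item[{\rm(a)}] Let $g\geq2$, and let $e$ be any odd integer. As $B\to\infty$, the proportion of the curves $C_f$ of height at most $B$ that have a point of degree $e$ with $H(x:y)\leq B^\kappa$ tends to $0$.
\item[{\rm(b)}] Let $g\geq1$. As $B\to\infty$, the proportion of the curves \eqref{eq:odd} of height at most $B$ whose Jacobian has a nonzero rational point of height $H\leq B^\kappa$ tends to $0$. Here $H$ is taken in any fixed projective embedding of the relative Jacobian.
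\end{enumerate}
\end{corollary}

\begin{proof}
In both families the generic Jacobian is geometrically simple, and by Torelli's theorem it is not defined over $\overline\Q$. For (a), take $X=\Pic^e$, which has no $K$-point by Lemma \ref{lem:pic}. The sum of the conjugates of the given point is a rational point of $X$, of height $B^{O(1)}$ by \eqref{eq:funct}. For (b), take $X=\Pic^0$, whose only $K$-point is $0$, and cover the box by cubes as in \S\ref{sec:odd}. In each case Theorem \ref{thm:poly} applies.
\end{proof}

\section{Binary forms that represent a square}\label{sec:count}

We now return to the curves $C_f$, and count those with a rational point. We write a rational point as $(x,y,z)$ with $x,y$ coprime integers, and call $\max(|x|,|y|)$ its height. Put
$$c_n=\sum_{(x:y)\in\P^1(\Q)}c(x,y),\qquad c(x,y)=\int_{\substack{f\in[-1,1]^{n+1}\\ f(x,y)>0}}\frac{df}{2\sqrt{f(x,y)}}.$$

\begin{theorem}\label{thm:count}
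Let $n\geq6$ be even. The series $c_n$ converges. As $B\to\infty$, the number of separable integral binary forms $f$ of degree $n$ and height at most $B$ with $C_f(\Q)\neq\emptyset$ is asymptotic to $c_nB^{n+1/2}$. The average of $\#C_f(\Q)$ over all separable integral forms of height at most $B$ is asymptotic to $2^{-n}c_nB^{-1/2}$.
\end{theorem}

The locally soluble curves have positive density \cite{PS99}, so $100\%$ of them violate the Hasse principle. The main term comes from points of height at most $B$, and was computed for $n=6$ by Stoll \cite{St}. The substance of the theorem is the following bound.

\begin{proposition}\label{prop:large}
There is a $\delta>0$ such that only $O(B^{n+1/2-\delta})$ of the curves $C_f$ of height at most $B$ have a rational point of height greater than $B$.
\end{proposition}

We will show that, above a line in the space of forms, such points lie on boundedly many curves. Only sections and double covers of the line can then contribute as much as $B^{1/2}$ values. The next two subsections study these curves, first arithmetically and then geometrically.

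\subsection{Square values of a polynomial}

Write $\rad(a)$ for the product of the primes dividing $a$.

\begin{lemma}\label{lem:rad}
Let $\eta>0$, and let $\Phi\in\Z[u]$ be controlled. There are $O(1)$ integers $1\leq u\leq T$ with $\Phi(u)\neq0$ and
$$h\big(u\Phi'(u)/\Phi(u)\big)>\log\rad(u\Phi(u))+\eta\log T.$$
\end{lemma}

\begin{proof}
We may assume that $T$ is large. By Noetherian induction, it suffices to treat the $\Phi$ in a dense open subset of each closed subvariety $\Xi\neq\{0\}$ of the space of polynomials of bounded degree. Choose a transcendence basis $\xi_1,\ldots,\xi_d$ of $\Q(\Xi)$. Choose an integral polynomial $G$ in the coefficients of $\Phi$ such that the open set $G\neq0$ of $\Xi$ is nonempty and smooth, and the $\xi_i$ are units on it. Let $Y\subset\Xi\times\A^k$ be the open set where $G(\Phi)\prod_ju_j\Phi(u_j)\neq0$. Apply Corollary \ref{cor:gauss} to the $2^k$ forms
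$$\dlog\xi_1\wedge\cdots\wedge\dlog\xi_d\wedge\beta_1\wedge\cdots\wedge\beta_k,\qquad\beta_j\in\{\dlog u_j,\ \dlog\Phi(u_j)\},$$
omitting any that vanish. At integer points outside a proper closed subset of $Y$, this gives
$$\sum_jh\big(u_j\Phi'(u_j)/\Phi(u_j)\big)\leq\log|G(\Phi)|+\sum_j\log\rad(u_j\Phi(u_j))+\eps h(\Phi,u)+O(1).$$
We have $\log|G(\Phi)|\leq c\log T$ with $c$ independent of $k$. Take $k\eta>c+1$, and then $\eps$ small. The inequality fails when all the $u_j$ belong to the set $\Sigma$ being counted. So $\Sigma^k$ lies in the zero set of $R(\Phi;u_1,\ldots,u_k)$, for a fixed nonzero $R\in\Q[\Xi\times\A^k]$. On a dense open subset of $\Xi$ the polynomial $R(\Phi;\cdot)$ is nonzero, and then $\#\Sigma\leq\deg R$.
\end{proof}

\begin{lemma}\label{lem:squares}
Let $\Phi\in\Z[t]$ be controlled, primitive, separable, and nonconstant, and let $c\in\Q^\times$. The number of integers $|t|\leq T$ for which $c\Phi(t)$ is a square is $O(T^{1/2-\delta})$, unless
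\begin{equation}\label{eq:linear}
\Phi=qt+a\quad\text{with}\quad|q|\leq T^{11/20},\quad|a|\leq2T^{31/20}.
\end{equation}
Here $\delta>0$ and the implied constant depend only on the constants that control $\Phi$.
\end{lemma}

\begin{proof}
Put $d=\deg\Phi$ and $\eta=1/200$. We may assume that $T$ is large and $c$ is a squarefree integer, and we may ignore the roots of $\Phi$. Then every $t$ being counted satisfies $c\mid\Phi(t)$ and $\rad\Phi(t)\leq|c\Phi(t)|^{1/2}$.

First consider the $t$ for which $|c|$ or $\gcd(\Phi(t),\Phi'(t))$ exceeds $T^\eta$. Then $\Phi(t)$ has a divisor $l>T^\eta$ that either equals $|c|$ or divides the resultant of $\Phi$ and $\Phi'$. There are $O(T^\eps)$ such $l$, all of size $T^{O(1)}$. Since $\Phi$ is primitive, $p^b\mid\Phi(t)$ implies that $t-\alpha$ has $p$-adic valuation at least $b/d$ for some root $\alpha\in\overline\Q_p$. So the solutions of $l\mid\Phi(t)$ lie in $O(T^\eps)$ progressions, with a modulus between $l^{1/d}$ and $l$. Apply Lemma \ref{lem:hb} to $w^2-c\Phi$ on each progression. These $t$ number $O(T^{1/2-\eta/(2d)+\eps})$ in total.

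Next consider the remaining $t$ with $|\Phi(t)|>T^{1+9\eta}$. Put $L=T^{1/2+\eta}$. By the divisor bound, for each such $t$ at least $L/2$ integers $1\leq u\leq L$ have $\gcd(u,\Phi(t))\leq T^\eta$. For these $u$,
\begin{align*}
h\big(u\Phi'(t)/\Phi(t)\big)&\geq\log|\Phi(t)|-2\eta\log T,\\
\log\rad(u\Phi(t))&\leq\tfrac12\log|\Phi(t)|+\big(\tfrac12+\tfrac32\eta\big)\log T,
\end{align*}
so the first quantity exceeds the second by more than $\eta\log T$. By Lemma \ref{lem:rad}, applied to the translates of $\Phi$, each of the $O(T)$ possible values of $t-u$ arises from $O(1)$ such pairs $(t,u)$. Hence these $t$ number $O(T/L)=O(T^{1/2-\eta})$.

Finally, consider the $t$ with $|\Phi(t)|\leq T^{1+9\eta}$. If $d\geq3$, each is within $T^{(1+9\eta)/3}$ of a complex root of $\Phi$, which suffices. If $d=2$, completing the square in $w^2=c\Phi(t)$ gives an equation $X^2-Aw^2=M$, with nonzero integers $A,M$ of size $T^{O(1)}$. This has $O(T^\eps)$ solutions of size $T^{O(1)}$, by the divisor bound and the structure of the units of a quadratic field. If $\Phi=qt+a$ and $|q|>T^{11/20}$, there are $O(T^{1/2-\eta})$ such $t$. If $|q|\leq T^{11/20}$ and there is even one such $t$, then \eqref{eq:linear} holds.
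\end{proof}

\subsection{Sections and double sections}

Let $X\subset V\times\A^2$ be the variety $z^2=f(x,1)$, of dimension $n+2$. Above the line through $f$ with direction $v$, it gives the surface
$$X_{f,v}:\ z^2=f(x,1)+t\,v(x,1).$$
A {\it parabolic curve} of degree $d\geq1$ on $X_{f,v}$ is the closure of the image of a map
$$s\mapsto(t,x,z)=(\tau+s^2,x(s),z(s)),$$
where $\tau\in\CC$, $x,z\in\CC(s)$, and $\deg x=d$. Thus $x$ is nonconstant by definition. A section over the $t$-line with nonconstant $x$ is a parabolic curve.

\begin{lemma}\label{lem:parab}
Suppose that $f,v\in V(\CC)$ have no common root, and that $v$ is separable. Then $X_{f,v}$ contains only finitely many parabolic curves of each degree.
\end{lemma}

\begin{proof}
The maps of a given degree are parametrized by a scheme of finite type. If there were infinitely many images, we could find a curve $\Lambda$ and a dominant rational map $\psi$ from $\Lambda\times\A^1$ to $X_{f,v}$ of the above shape, with $\tau\in\CC(\Lambda)$ and $x$ depending on $s$.

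Complete the fibers of $X_{f,v}\to\A^1$ in the weighted projective plane $\P(1,1,g+1)$. The resulting surface is proper over $\A^1$, and is smooth because $f$ and $v$ have no common root. As $g\geq2$, the forms
$$\alpha_i=x^i\,dx\wedge dt/z\qquad(i=0,1)$$
are regular on it. Above the generic point of $\Lambda$, the map $\psi$ extends to all $s\in\A^1$ by properness. So $\psi^*\alpha_i=a_i(s)\,d\lambda\wedge ds$ with $a_i\in\CC(\Lambda)[s]$, where $\lambda$ is a nonconstant function on $\Lambda$.

Near $t=\infty$, put $t=\sigma^{-2}$ and $z=\zeta/\sigma$. The surface becomes $\zeta^2=v(x,1)+\sigma^2f(x,1)$, whose completion is smooth and proper near $\sigma=0$ since $v$ is separable. There
$$\alpha_i=-2\sigma^{-2}\,x^i\,dx\wedge d\sigma/\zeta$$
is $\sigma^{-2}$ times a regular form. Now $\sigma=(\tau+s^2)^{-1/2}$ is a uniformizer of $\CC(\Lambda)[[1/s]]$. So $\psi^*\alpha_i$ has at most a double pole along $s=\infty$, where $d\lambda\wedge ds$ has exactly a double pole. Hence $a_0$ and $a_1$ are independent of $s$. As $\psi$ is dominant, $a_0\neq0$. Then $x=a_1/a_0$ is independent of $s$, a contradiction.
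\end{proof}

\begin{lemma}\label{lem:multi}
Let $X'$ be a proper closed subset of $X$, defined over $\Q$. There is a $\delta>0$ such that only $O(B^{n+1/2-\delta})$ integral forms of height at most $B$ lie below a point of $X'(\Q)$ with $H(x)>B$.
\end{lemma}

\begin{proof}
Let $Y$ be an irreducible component of $X'$. If $Y$ does not dominate $V$, or is not geometrically integral, then its rational points lie above a hypersurface and contribute $O(B^n)$. Otherwise $Y\to V$ is generically finite, of degree $e\geq2$ by Lemma \ref{lem:pic}. If $e\geq3$, Lemma \ref{lem:cover} gives $O(B^{n+1/3+\eps})$.

Suppose that $e=2$, and write $\Q(Y)=K(\sqrt F)$ with $F\in\Q[V]$ squarefree and nonconstant. Outside a hypersurface, the forms being counted make $F(f)$ a square. If $\deg F\geq2$, choose an integral direction $v$ at which the leading form of $F$ does not vanish. For $f$ outside a hypersurface, $F(f+tv)$ is separable of degree $\deg F$. Applying Lemma \ref{lem:squares} on each of $O(B^n)$ lines gives the bound.

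Finally suppose that $\deg F=1$. We claim that $x$ is constant on $Y$, so that $Y$ contributes nothing for large $B$. Suppose not. The group $\SL_2(\CC)$ acts on $V$, and compatibly on the family of curves $C_f$. The translate $\gamma Y$ is birational to the double cover of $V$ branched along $\gamma\Pi$, where $\Pi$ is the hyperplane $F=0$, and $x$ is nonconstant on $\gamma Y$. For general $(\gamma,f,v)$, the part of $\gamma Y$ above the line $f+tv$ is a curve with function field $\CC(\sqrt{t-\tau})$, where $f+\tau v\in\gamma\Pi$. The function $x$ has bounded degree on this curve. It is nonconstant there, because any two points of $\gamma Y$ lie above a common line. So the curve is parabolic. As $V$ is an irreducible representation, $\Pi$ is not invariant. Hence, on a fixed general line, $\tau$ takes infinitely many values as $\gamma$ varies. This contradicts Lemma \ref{lem:parab}.
\end{proof}

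\subsection{Points of large height}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Call a rational point {\it large} if its height exceeds $B$. On a curve of height at most $B$, a large point has $y\neq0$ and $z\neq0$. The family $X\to V$ is hyperbolic. So by Lemma \ref{lem:height}, after discarding the $O(B^n)$ forms on a hypersurface, we may assume that all points have height $B^{O(1)}$. Fix $v=x^n+y^n$, take $T=2B$, and assume that $B$ is large.

\medskip\noindent{\it Step 1: the large points above a line lie on a controlled curve.}
Put $k=2n+4$. On $V\times(\A^1\times\P^1)^k$, with coordinates $f$, $t_j$, and $(x_j:y_j)$, put
$$F_j=f(x_j,y_j)+t_jv(x_j,y_j).$$
Let $Y$ be the open set where $f_0\cdots f_nF_1\cdots F_k\neq0$. In the charts $y_j=1$, consider the forms
$$\dlog f_0\wedge\cdots\wedge\dlog f_n\wedge\bigwedge_{j=1}^k\frac{x_j^{i_j}\,dx_j\wedge dt_j}{F_j},\qquad0\leq i_j\leq n-2.$$
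They are regular on all of $Y$, because $i_j\leq n-2$. They are also logarithmic. Indeed, within this product the $j$th factor may be replaced by
$$\frac{x_j^{i_j}\,dx_j}{v(x_j,1)}\wedge\dlog F_j,$$
and $x^i\,dx/v(x,1)$ is a $\overline\Q$-linear combination of the forms $\dlog(x-\alpha)$, where $\alpha$ runs over the roots of $v$.

Let $f$ be integral of height at most $B$, with nonzero coefficients. Take $k$ large points, of logarithmic heights $h_j$, on curves $C_{f+t_jv}$ that are being counted. The projective point defined by our forms has logarithmic height $(n-2)\sum h_j$. Each $F_j$ is a nonzero square, of size $O(B\exp(nh_j))$, so
$$N_Y\leq(n+1)\log B+\frac12\sum_j(\log B+nh_j)+O(1).$$
Our tuple has logarithmic height $O(\log B)$. So outside a proper closed subset of $Y$, Corollary \ref{cor:gauss} with small $\eps$ gives
$$\Big(\frac n2-2\Big)\sum_jh_j\leq\Big(n+1+\frac k2+\frac12\Big)\log B+O(1)=\Big(k-\frac12\Big)\log B+O(1).$$
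But the left side exceeds $k\log B$. Hence all these tuples are zeros of one fixed nonzero polynomial $R(f;t_1,x_1,\ldots,t_k,x_k)$, where $x_j$ now denotes the affine coordinate.

Discard the $O(B^n)$ forms $f$ that have a zero coefficient, or share a root with $v$, or make $R(f;\cdot)$ vanish identically. The remaining forms lie on $O(B^n)$ lines of direction $v$. On each line choose one of them, $f$, as origin, and let $\Sigma$ be the set of pairs $(t,x)$ given by the large points being counted. Here $t$ is an integer with $|t|\leq T$. The nonzero polynomial $R(f;\cdot)$ vanishes on $\Sigma^k$. Substitute elements of $\Sigma$ for successive pairs of variables, for as long as this can be done without making the polynomial zero. Then take a nonzero coefficient with respect to all the remaining variables except the next pair. We obtain a nonzero controlled polynomial $G(t,x)$ that vanishes on $\Sigma$.

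\medskip\noindent{\it Step 2: the components of this curve.}
The curve $G=0$ on $X_{f,v}$ has $O(1)$ irreducible components over $\Q$. A component on which $t$ is constant contributes at most one form. Let $\Gamma$ be any other component, of degree $e$ over the $t$-line. For some bounded integer $j$, the function $w=x+jz$ generates $\Q(\Gamma)$ over $\Q(t)$. Its irreducible equation divides the resultant in $x$ of $G$ and $(w-x)^2-j^2(f+tv)(x,1)$, and so is controlled.

If $e\geq3$, then $\Gamma$ contributes $O(B^{1/3+\eps})$ values of $t$, by Lemma \ref{lem:hb}. If $e=2$, the discriminant of the equation is $c\Phi(t)$ times the square of a polynomial, with $\Phi$ controlled, primitive, and separable. When $\Phi=1$, the constant $c$ is not a square and the contribution is $O(1)$. Otherwise it is $O(B^{1/2-\delta})$ by Lemma \ref{lem:squares}, unless \eqref{eq:linear} holds. Summed over the $O(B^n)$ lines, all these contributions are acceptable. We are left with the components with $e=1$, and those with $e=2$ that satisfy \eqref{eq:linear}. They are geometrically integral.

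Suppose first that $x$ is nonconstant on $\Gamma$. Then $\Gamma$ is a parabolic curve of degree at most a constant $d_0$. Consider the union of all parabolic curves of degree at most $d_0$, above all lines $f+tv$ with $f$ prime to $v$. These lines form a family of dimension $n$, the curves are parametrized by a scheme of finite type over $\Q$, and by Lemma \ref{lem:parab} there are finitely many above each line. So the union lies in a closed subset $X'\subset X$ of dimension at most $n+1$, defined over $\Q$ and independent of $B$. Lemma \ref{lem:multi} bounds the total contribution of these components.

Suppose finally that $x$ takes a constant value $x_0\in\Q$ on $\Gamma$, with $H(x_0)>B$. Since $v(x_0,1)\neq0$, the curve $\Gamma$ is $z^2=f(x_0,1)+tv(x_0,1)$. Thus $e=2$, and in \eqref{eq:linear} we have $a/q=f(x_0,1)/v(x_0,1)$. The nonzero integral form $F=qf-av$ has height $O(B^{31/20})$ and vanishes at $x_0$. It is therefore the product of a linear form of height $M=H(x_0)$ and an integral form of degree $n-1$ and height $O(B^{31/20}/M)$. The number of possible $F$ is
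$$\ll\sum_{M>B}M\big(B^{31/20}/M\big)^n\ll B^{2+11n/20}.$$
The pair $(q,F)$ determines the line. So this case occurs on $O(B^{2+11(n+1)/20})$ lines, which is $O(B^{n-3/20})$ as $n\geq6$. By Lemma \ref{lem:hb}, each of these lines contributes $O(B^{1/2+\eps})$. This completes the proof.
\end{proof}

\subsection{Points of small height}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Fix coprime $x,y$ with $M=\max(|x|,|y|)\leq B$, say $M=|x|$. Let $A(x,y)$ be the number of separable integral forms of height at most $B$ for which $f(x,y)$ is a square. The value $f(x,y)$ determines $f_n$ modulo $x$. Together with $f_n$ it determines $f_{n-1}$ modulo $x$, and so on, until $f_0$ is determined exactly. So each value is taken by $O((B/M)^n)$ forms. There are $O(B^{1/2}M^{n/2})$ possible square values, whence
\begin{equation}\label{eq:small}
A(x,y)\ll B^{n+1/2}M^{-n/2}.
\end{equation}
There are $O(M)$ points of $\P^1(\Q)$ of height $M$, and $\sum M^{1-n/2}$ converges since $n\geq6$.

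Now hold $(x:y)$ fixed. The linear form $f\mapsto f(x,y)$ is primitive. So it takes an integer value $m$ at $B^n\mu(m/B)+O(B^{n-1})$ forms of height at most $B$, where $\mu$ is the density of the pushforward of Lebesgue measure on $[-1,1]^{n+1}$. The function $\mu$ is bounded, compactly supported, and piecewise continuous. Summing over $m=z^2$, and removing the $O(B^n)$ inseparable forms, we get
$$A(x,y)\sim B^{n+1/2}\int_0^\infty\mu(z^2)\,dz=c(x,y)B^{n+1/2}.$$
By \eqref{eq:small} and dominated convergence, $c_n$ is finite, and the sum of $A(x,y)$ over all points of height at most $B$ is asymptotic to $c_nB^{n+1/2}$.

With Proposition \ref{prop:large}, this gives the upper bound in the first assertion. For the lower bound, note that two fixed distinct points of $\P^1(\Q)$ give independent linear forms in $f$. These are simultaneously squares for only $O(B^n)$ forms. So inclusion--exclusion over any finite set of points gives the corresponding partial sum of $c_n$ as an asymptotic lower bound.

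For the second assertion, each pair $(f,(x:y))$ counted above gives two points of $C_f$, except for the $O(B^n)$ pairs with $f(x,y)=0$. So the points of height at most $B$ number $(2c_n+o(1))B^{n+1/2}$ in all. Vojta's inequality implies that rational points are not dense on a variety of general type, and hence, by \cite[Theorem 1.1]{CHM}, that $\#C_f(\Q)$ is bounded in terms of $g$. The large points therefore number $O(B^{n+1/2-\delta})$, by Proposition \ref{prop:large}. Dividing by the number of separable forms, which is asymptotic to $(2B)^{n+1}$, gives the average.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} D.\ Abramovich, A high fibered power of a family of varieties of general type dominates a variety of general type, {\it Invent.\ Math.} {\bf 128} (1997), 481--494.

\bibitem{AK} D.\ Abramovich and K.\ Karu, Weak semistable reduction in characteristic $0$, {\it Invent.\ Math.} {\bf 139} (2000), 241--273.

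\bibitem{AV} D.\ Abramovich and J.\ F.\ Voloch, Lang's conjectures, fibered powers, and uniformity, {\it New York J.\ Math.} {\bf 2} (1996), 20--34.

\bibitem{Bh} M.\ Bhargava, Most hyperelliptic curves over $\Q$ have no rational points, arXiv:1308.0395.

\bibitem{BG} M.\ Bhargava and B.\ H.\ Gross, The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point, arXiv:1208.1007.

\bibitem{AIT2} M.\ Bhargava, B.\ H.\ Gross, and X.\ Wang, Arithmetic invariant theory II, arXiv preprint (2013).

\bibitem{BGW} M.\ Bhargava, B.\ H.\ Gross, and X.\ Wang, A positive proportion of locally soluble hyperelliptic curves over $\Q$ have no point over any odd degree extension, {\it J.\ Amer.\ Math.\ Soc.} {\bf 30} (2017), 451--493.

\bibitem{BSW} M.\ Bhargava, A.\ Shankar, and X.\ Wang, Geometry-of-numbers methods over global fields II: Coregular representations, arXiv:2604.16978.

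\bibitem{BGP} E.\ Bombieri, A.\ Granville, and J.\ Pintz, Squares in arithmetic progressions, {\it Duke Math.\ J.} {\bf 66} (1992), 369--385.

\bibitem{BHB} T.\ D.\ Browning and D.\ R.\ Heath-Brown, Plane curves in boxes and equal sums of two powers, {\it Math.\ Z.} {\bf 251} (2005), 233--247.

\bibitem{CHM} L.\ Caporaso, J.\ Harris, and B.\ Mazur, Uniformity of rational points, {\it J.\ Amer.\ Math.\ Soc.} {\bf 10} (1997), 1--35.

\bibitem{Ein} L.\ Ein, Subvarieties of generic complete intersections, {\it Invent.\ Math.} {\bf 94} (1988), 163--169; II, {\it Math.\ Ann.} {\bf 289} (1991), 465--471.

\bibitem{Gr} A.\ Granville, Rational and integral points on quadratic twists of a given hyperelliptic curve, {\it Int.\ Math.\ Res.\ Not.} (2007).

\bibitem{HB} D.\ R.\ Heath-Brown, The density of rational points on curves and surfaces, {\it Ann.\ of Math.} {\bf 155} (2002), 553--595.

\bibitem{Ih} S.\ Ih, Height uniformity for algebraic points on curves, {\it Compositio Math.} {\bf 134} (2002), 35--57.

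\bibitem{Jo} J.-P.\ Jouanolou, {\it Th\'eor\`emes de Bertini et applications}, Progr.\ Math.\ {\bf 42}, Birkh\"auser, 1983.

\bibitem{Ka} Y.\ Kawamata, Minimal models and the Kodaira dimension of algebraic fiber spaces, {\it J.\ Reine Angew.\ Math.} {\bf 363} (1985), 1--46.

\bibitem{Ko} J.\ Koll\'ar, Subadditivity of the Kodaira dimension: fibers of general type, {\it Adv.\ Stud.\ Pure Math.} {\bf 10} (1987), 361--398.

\bibitem{LS} J.\ Laga and A.\ Swaminathan, A positive proportion of monic odd-degree hyperelliptic curves of genus $g\geq4$ have no unexpected quadratic points, arXiv:2405.09421.

\bibitem{LT1} J.\ Laga and J.\ Thorne, $100\%$ of odd hyperelliptic Jacobians have no rational points of small height, preprint.

\bibitem{LT2} J.\ Laga and J.\ Thorne, Lower bounds on heights of odd degree points of hyperelliptic curves, preprint.

\bibitem{McK} D.\ McKinnon, Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces, {\it Bull.\ London Math.\ Soc.} {\bf 43} (2011), 1111--1118.

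\bibitem{OAI} OpenAI, preprint on Vojta's height inequality (2026), with the Lean declaration\\ \texttt{OAI.NumberTheory.Vojta.truncated\_height\_inequality}; as quoted in \cite[Appendix A]{Manin}.

\bibitem{PS99} B.\ Poonen and M.\ Stoll, The Cassels--Tate pairing on polarized abelian varieties, {\it Ann.\ of Math.} {\bf 150} (1999), 1109--1149.

\bibitem{PS} B.\ Poonen and M.\ Stoll, Most odd degree hyperelliptic curves have only one rational point, {\it Ann.\ of Math.} {\bf 180} (2014), 1137--1166.

\bibitem{PV} B.\ Poonen and J.\ F.\ Voloch, Random Diophantine equations, in {\it Arithmetic of higher-dimensional algebraic varieties}, Progr.\ Math.\ {\bf 226}, Birkh\"auser, 2004, 175--184.

\bibitem{SW} A.\ Shankar and X.\ Wang, Rational points on hyperelliptic curves having a marked non-Weierstrass point, {\it Compositio Math.} {\bf 154} (2018), 188--222.

\bibitem{St} M.\ Stoll, On the average number of rational points on curves of genus 2, arXiv:0902.4165.

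\bibitem{Te} M.\ Temkin, Metrization of differential pluriforms on Berkovich analytic spaces, in {\it Nonarchimedean and tropical geometry}, Springer, 2016, 195--285.

\bibitem{Ue} K.\ Ueno, {\it Classification theory of algebraic varieties and compact complex spaces}, Lecture Notes in Math.\ {\bf 439}, Springer, 1975.

\bibitem{Voi} C.\ Voisin, On a conjecture of Clemens on rational curves on hypersurfaces, {\it J.\ Differential Geom.} {\bf 44} (1996), 200--213; correction, {\bf 49} (1998), 601--611.

\bibitem{Vo87} P.\ Vojta, {\it Diophantine approximations and value distribution theory}, Lecture Notes in Math.\ {\bf 1239}, Springer, 1987.

\bibitem{Vo98} P.\ Vojta, A more general $abc$ conjecture, {\it Int.\ Math.\ Res.\ Not.} (1998), 1103--1116.

\bibitem{Vo00} P.\ Vojta, Diagonal quadratic forms and Hilbert's tenth problem, {\it Contemp.\ Math.} {\bf 270} (2000), 261--274.

\bibitem{Wa} Y.\ Walkowiak, Th\'eor\`eme d'irr\'eductibilit\'e de Hilbert effectif, {\it Acta Arith.} {\bf 116} (2005), 343--362.

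\bibitem{Xu} G.\ Xu, Subvarieties of general hypersurfaces in projective space, {\it J.\ Differential Geom.} {\bf 39} (1994), 139--172.

\bibitem{Za} Yu.\ G.\ Zarhin, Hyperelliptic Jacobians without complex multiplication, {\it Math.\ Res.\ Lett.} {\bf 7} (2000), 123--132.

\bibitem{Cond} {\it Counting elliptic curves over $\Q$ by conductor}, arXiv:2612.24983.

\bibitem{Manin} {\it Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

\end{thebibliography}

\end{document}
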